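# Real and equivariant contact structures: existence and classification in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cengiz and Öztürk constructed anti-invariant ("real") contact structures on 3-manifolds with an involution. We prove a full h-principle in every odd dimension and for every finite group, and more generally for closed orbifolds. Each equivariant formal homotopy class contains a contact structure. Up to equivariant isotopy, it contains exactly one that is overtwisted on the isotropy strata. In dimension three we obtain an explicit necessary and sufficient condition for existence, which also corrects the Cengiz–Öztürk theorem for free involutions. For involutions with fixed points, we determine which overtwisted structures can be made real.

## 1. Introduction

### 1.1. Previous results

A *real 3-manifold* $(M,c)$ is a closed connected oriented 3-manifold with an orientation-preserving involution $c\ne\mathrm{id}$. Its fixed set $F$ is a link, possibly empty. A cooriented hyperplane field is *real* if it is defined by a form with $c^*\alpha=-\alpha$. Contact structures on oriented 3-manifolds are taken to be positive.

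- The main theorem of Cengiz and Öztürk [CÖ] states that every real 3-manifold has a real contact structure. They deduce that on an integral homology sphere every overtwisted structure is isotopic to a real one. We will see that both statements can fail when $F=\emptyset$.
- Herr [He] and Ganguli [Ga] constructed contact structures on oriented 3-orbifolds with cyclic local groups. Ganguli asked whether Eliashberg's classification extends to them.
- Tight real structures have been studied on particular manifolds, for example in [ÖS, To].
- Li [Li] and Guth and Manolescu [GM] determined which spin$^c$ structures come from real vector fields.
- Without symmetry, overtwisted structures were classified by Eliashberg [El] in dimension three and by Borman, Eliashberg and Murphy [BEM] in all dimensions.

For non-free actions, I know of no earlier general existence theorem above dimension three, and of no classification of overtwisted structures in any dimension.

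### 1.2. The h-principle

Let $X$ be a closed effective orbifold of dimension $2n+1\ge3$. A *sign bundle* $L$ is a real line orbibundle with structure group $\{\pm1\}$. Over a linear chart $V/\Gamma$ it is given by a character $\varepsilon:\Gamma\to\{\pm1\}$. An $L$-valued form is locally a form $\beta$ on $V$ with $g^*\beta=\varepsilon(g)\beta$. Isotopies are flows of time-dependent vector fields on $X$. They act on $L$-valued forms by parallel transport in $L$.

The main example is $X=M/G$, for a finite group $G$ with a character $\varepsilon:G\to\{\pm1\}$. Then $L$-valued forms are forms on $M$ with $g^*\beta=\varepsilon(g)\beta$, and isotopies are $G$-equivariant isotopies. The real case is $G=\{1,c\}$ with $\varepsilon(c)=-1$.

A *formal contact form* is a pair $\sigma=(\alpha,\omega)$ of $L$-valued forms, of degrees 1 and 2, with $\alpha\wedge\omega^n$ nowhere zero. It is *genuine* if $\omega=d\alpha$, and we then identify it with the contact form $\alpha$. Homotopies are through formal contact forms, and families are smooth.

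Let $X_k$ be the set of points whose local group has order $k$. The connected components of the $X_k$ are manifolds, called *strata*. A stratum is of *contact type* if $\varepsilon$ is trivial on its local group, and *isotropic* otherwise. A contact form restricts to a contact form on each stratum of contact type (Lemma 1).

We call a contact form **stratumwise overtwisted** if its restriction to every contact-type stratum of dimension at least 3 is overtwisted. For a real contact manifold, this just means that there is an overtwisted disc $\Delta$ with $\Delta\cap c(\Delta)=\emptyset$.

**Theorem A.** *Let $X$ and $L$ be as above.*

1. *Every formal contact form is homotopic to a stratumwise overtwisted contact form.*
2. *Two stratumwise overtwisted contact forms that are formally homotopic define isotopic contact structures.*
3. *In each contact-type stratum $S$ of dimension at least 3, fix a disc $\Delta_S$ and a germ of contact form on $S$ for which $\Delta_S$ is an overtwisted disc. Consider formal contact forms that restrict to these germs. Every family of them over $D^m$ that is genuine over $\partial D^m$ is homotopic, rel $\partial D^m$ and through such families, to a genuine family.*

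**Corollary A′.** *A closed manifold $M^{2n+1}$ with an involution has a real contact structure if and only if $TM\cong E\oplus\mathbb R_-$ equivariantly. Here $E$ is a complex vector bundle on which the involution acts antilinearly, and $\mathbb R_-$ is the trivial line bundle with the sign action.*

For example, the product of a closed real contact manifold with the complex locus of any smooth real projective variety has a real contact structure.

### 1.3. Dimension three

In dimension three the formal problem can be solved explicitly.

**Theorem B.** *Let $X$ be a closed connected oriented 3-orbifold, with underlying manifold $|X|$, and let $L$ be a sign bundle. A positive $L$-valued contact form exists if and only if the following three conditions hold.*

- **(B1)** *Each local group is cyclic with $\varepsilon$ trivial, or has order two with $\varepsilon$ nontrivial, or is dihedral of order $2m\ge4$ with $\ker\varepsilon$ cyclic of order $m$.*
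- **(B2)** *$L$ is trivial on each contact-type stratum that is a circle.*
- **(B3)** *If $\varepsilon$ is trivial on every local group, so that $L$ descends to $|X|$, then $w_1(L)^3=0$ in $H^3(|X|;\mathbb Z/2)$.*

For a real 3-manifold, write $\pi:M\to Q$ for the projection to the manifold $Q=|M/c|$. Conditions (B1) and (B2) are automatic, so we obtain the following.

**Corollary B′.** *A real 3-manifold has a real contact structure if and only if either $F\neq\emptyset$, or $F=\emptyset$ and the class $w\in H^1(Q;\mathbb Z/2)$ of the double cover satisfies $w^3=0$.*

Thus [CÖ, Theorem 1.1 and Corollary 1.5], which allow $F=\emptyset$, fail for the antipodal map of $S^3$. One can check this directly. In a left-invariant coframe, a real contact form would be an odd map $S^3\to\mathbb R^3\setminus0$, which contradicts the Borsuk–Ulam theorem. The class $w^3$ is familiar from Borsuk–Ulam theory; see [MB].

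For cooriented plane fields $\xi,\xi_0$, let $d(\xi,\xi_0)\in H_1(M;\mathbb Z)$ be Poincaré dual to the difference of their spin$^c$ structures.

**Theorem C.** *Let $(M,c)$ be a real 3-manifold.*

1. *Suppose $F\ne\emptyset$, and let $\xi_0$ be any real contact structure. An overtwisted structure $\xi$ is isotopic to a real one if and only if $\pi_*d(\xi,\xi_0)=0$ in $H_1(Q;\mathbb Z)$. In that case $\xi$ is isotopic to infinitely many real contact structures, no two of which are equivariantly isotopic.*
2. *Every overtwisted structure on $M$ is isotopic to a real one if and only if $Q$ is an integral homology sphere.*

Part 2 applies, for instance, to the double branched cover of every link in $S^3$.

If $M$ is an integral homology sphere and $F\ne\emptyset$, then $F$ is a knot by Smith theory. It is Legendrian for every real contact structure $\xi$. Write $\mathrm{tb}(\xi)$ for its Thurston–Bennequin number.

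**Theorem D.** *Let $(M,c)$ be a real integral homology sphere with $F\neq\emptyset$, and fix a real contact structure $\xi_0$. The map*
$$\xi\longmapsto (h,t)=\big(d_3(\xi)-d_3(\xi_0),\ \mathrm{tb}(\xi)-\mathrm{tb}(\xi_0)\big)$$
*is a bijection from the equivariant isotopy classes of stratumwise overtwisted real contact structures onto $\{(h,t)\in\mathbb Z^2: t\equiv 2h \bmod 4\}$.*

Section 7 settles the case of $S^1\times S^2$ left open in [CÖ].

The only deep input is [BEM]. We apply it to one stratum at a time, as is customary for equivariant h-principles (compare [Bi]). We pass from a stratum to its neighbourhood using the homotopy operator of the relative Poincaré lemma. This operator is linear, so it works with parameters and leaves genuine forms unchanged.

## 2. Local lemmas

Put $\Sigma_k=\bigcup_{j\ge k}X_j$. This set is compact. In a linear chart $V/\Gamma$ centred at a point of $X_k$, the set $X_k$ is $V^\Gamma$, and the chart misses $\Sigma_{k+1}$. Write $V=V^\Gamma\oplus N$, where $N$ is the unique invariant complement. There are finitely many strata, and every isotopy preserves each of them. Families are indexed by $p\in D^m$.

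**Lemma 1.**

(a) *Every $L$-valued form pulls back to zero on an isotropic stratum.*

(b) *Let $x$ lie in a contact-type stratum $S$. A pair $(\alpha,\omega)$ of $L$-valued forms is formal contact at $x$ if and only if $\omega|_N$ is nondegenerate, $\dim S$ is odd, and the pull-back of the pair to $S$ is formal contact at $x$.*

*Proof.* (a) Let $i:V^\Gamma\to V$ be the inclusion and let $\varepsilon(g)=-1$. Since $gi=i$, we have $i^*\beta=i^*g^*\beta=-i^*\beta$.

(b) The forms $\alpha_x$ and $\omega_x$ are $\Gamma$-invariant. Averaging over $\Gamma$ gives $\alpha_x(N)=0$ and $\omega_x(V^\Gamma,N)=0$. Hence $\alpha\wedge\omega^n=\alpha_S\wedge(\omega_S+\omega_N)^n$ at $x$. This vanishes unless $\dim N=2r$ is even, in which case it equals $\binom nr\alpha_S\wedge\omega_S^{n-r}\wedge\omega_N^r$. ∎

**Lemma 2 (extending homotopies).** *Let $\sigma_p$ be a family of formal contact forms on $X$, and let $S$ be a contact-type stratum. Let $\tau_{p,s}$, $s\in[0,1]$, be a homotopy of the restrictions $\sigma_p|_S$ that is stationary outside a compact set $K\subset S$. Then $\tau_{p,s}$ is the restriction of a homotopy of $\sigma_p$. That homotopy can be taken stationary outside any given neighbourhood of $K$, and stationary for each $p$ for which $\tau_{p,s}$ is stationary.*

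*Proof.* Cover $K$ by finitely many linear charts centred on $K$, with projections $\mathrm{pr}_j:V\to V^\Gamma$. Choose functions $\rho_j$, compactly supported in these charts, with $\sum\rho_j=1$ on $K$. Put
$$\tilde\sigma_{p,s}=\sigma_p+\sum_j\rho_j\,\mathrm{pr}_j^*(\tau_{p,s}-\tau_{p,0}).$$
This pair restricts to $\tau_{p,s}$ on $S$, and along $S$ it has the same $\omega|_N$ as $\sigma_p$. By Lemma 1(b) and compactness, all $\tilde\sigma_{p,s}$ are formal contact on some neighbourhood $O$ of $K$, which we may shrink. Choose $\chi:X\to[0,1]$ supported in $O$ and equal to 1 on $K$. Set $\sigma_{p,s}(x)=\tilde\sigma_{p,\chi(x)s}(x)$. ∎

**Lemma 3 (thickening).** *Let $\sigma_p=(\alpha_p,\omega_p)$ be a family of formal contact forms that is genuine on an open neighbourhood $U$ of $\Sigma_{k+1}$. Suppose that $\eta_p=\omega_p-d\alpha_p$ pulls back to zero on $X_k$. Then the family is homotopic to one that is genuine near $\Sigma_k$. The homotopy can be taken stationary:*

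- *at all points of $\Sigma_k$, and near $\Sigma_{k+1}$;*
- *outside any given neighbourhood of $\Sigma_k$;*
- *for each $p$ for which $\sigma_p$ is genuine.*

*Proof.* In a linear chart centred on $X_k$, write points as $(u,v)\in V^\Gamma\oplus N$ and put $m_t(u,v)=(u,tv)$. Define
$$(P\eta)_{(u,v)}=\int_0^1\eta_{(u,tv)}\big((0,v),\,dm_t(\cdot),\dots,dm_t(\cdot)\big)\,dt .$$
The operator $P$ commutes with $\Gamma$, so it acts on $L$-valued forms. It satisfies $dP+Pd=\mathrm{id}-m_0^*$, and every form in its image vanishes at all points of $V^\Gamma$. By hypothesis $m_0^*\eta_p=0$. Therefore
$$P\eta_p=0\quad\text{and}\quad dP\eta_p=\eta_p\qquad\text{at every point of }V^\Gamma. \tag{1}$$
These equalities hold on the whole tangent space $V$, not just after pull-back.

Cover the compact set $K=\Sigma_k\setminus U$ by finitely many such charts, with operators $P_j$. Choose $\rho_j$ as in Lemma 2, and put $\beta_p=\sum\rho_jP_j\eta_p$. This form vanishes near $\Sigma_{k+1}$. By (1), at each point of $X_k$ we have $\beta_p=0$ and
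$$d\beta_p=\Big(\sum\rho_j\Big)\eta_p=\eta_p .$$
The last equality holds because $\sum\rho_j=1$ on $K$ and $\eta_p=0$ on $U$.

So the pair $\sigma'_p=(\alpha_p+\beta_p,\ d(\alpha_p+\beta_p))$ equals $\sigma_p$ at every point of $\Sigma_k$, and also near $\Sigma_{k+1}$. By compactness, the segments from $\sigma_p$ to $\sigma_p'$ are formal contact on a neighbourhood $O$ of $\Sigma_k$, which we may shrink. Choose $\chi:X\to[0,1]$ supported in $O$ and equal to 1 near $\Sigma_k$. The required homotopy is $\sigma_p+s\chi(\sigma'_p-\sigma_p)$. If $\sigma_p$ is genuine, then $\eta_p=0$ and $\sigma'_p=\sigma_p$. ∎

Positive functions act on formal contact forms by
$$f\cdot(\alpha,\omega)=(f\alpha,\ f\omega+df\wedge\alpha).$$
This is a group action. It preserves genuineness and commutes with restriction to strata.

**Lemma 4 (Gray stability).** *Let $\sigma_p$ be a family of formal contact forms that is genuine on an open neighbourhood $U$ of $\Sigma_k$. There are a family $\psi_p$ of time-one maps of isotopies supported in $U$, and a family $f_p$ of positive functions equal to 1 outside $U$, such that $f_p\cdot\psi_p^*\sigma_p$ is independent of $p$ near $\Sigma_k$.*

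*Proof.* For $t\in[0,1]$, define $Y_{p,t}$ on $U$ by
$$\alpha_{tp}(Y_{p,t})=0,\qquad \iota_{Y_{p,t}}d\alpha_{tp}=-\partial_t\alpha_{tp}\ \text{ on }\ker\alpha_{tp}.$$
In a chart, both sides transform by $\varepsilon$. The unique solution is therefore invariant and defines a vector field on $U$.

Multiply it by a cutoff supported in $U$ and equal to 1 near $\Sigma_k$, and let $\psi_p$ be the time-one map. The flow preserves the compact set $\Sigma_k$. Hence trajectories starting close enough to $\Sigma_k$ stay where the cutoff is 1. For these starting points, the usual computation [Ge, Theorem 2.2.2] gives $\psi_p^*\alpha_p=a_p\alpha_0$ with $a_p>0$. Take $f_p=a_p^{-\chi}$, where $\chi$ is a cutoff with small support that equals 1 near $\Sigma_k$. ∎

## 3. The h-principle on one stratum

We use the following form of [BEM, Theorem 1.2]. That paper allows forms with coefficients in a local system, so coorientability is not required.

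**Theorem (Borman–Eliashberg–Murphy).** *Let $S$ be a manifold of odd dimension at least 3 with a sign bundle. Let $A\subset S$ be closed, with $S\setminus A$ nonempty and connected.*

(i) *A formal contact form that is genuine near $A$ is homotopic, rel a neighbourhood of $A$, to an overtwisted contact form.*

(ii) *Let $\sigma_p$ be a family of formal contact forms that is genuine for $p\in\partial D^m$. Suppose that near $A\cup\Delta$ all $\sigma_p$ agree with one contact form, for which $\Delta\subset S\setminus A$ is an overtwisted disc. Then the family is homotopic to a genuine family, rel $\partial D^m$ and rel a neighbourhood of $A\cup\Delta$.*

In [BEM], pairs are taken up to scale and $\omega$ is specified only on $\ker\alpha$. This makes no difference. A homotopy of hyperplane fields carries along the identification of the normal line bundle with $L$, up to a positive factor. The remaining choices, first of $\alpha$ and then of $\omega$, form convex sets. So the homotopies of [BEM] lift to pairs, with the stated relative conditions.

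To classify, we must deform a given formal path to a genuine one. Merely knowing that its ends can be joined would not allow the induction to continue. Case (b) below provides this.

**Proposition 5.** *Let $S$ be a connected manifold of odd dimension at least 3 with a sign bundle. Let $\sigma_p$ be a family of formal contact forms that is genuine for $p\in\partial D^m$. Suppose that outside a compact set it is genuine and independent of $p$. Assume one of the following:*

(a) *$m=0$;*

(b) *$m=1$, and both ends are overtwisted;*

(c) *near a disc $\Delta$, all $\sigma_p$ agree with one contact form for which $\Delta$ is an overtwisted disc.*

*Then the family is homotopic to a family of overtwisted contact forms, rel $\partial D^m$ and rel the complement of a compact set. In case (c) the homotopy is also stationary near $\Delta$.*

*Proof.* Throughout, let $A$ be the complement of a sufficiently large connected, relatively compact open set. Cases (a) and (c) are then (i) and (ii).

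For (b), write the path as $\sigma_t$, $t\in[0,1]$. For $i=0,1$, choose a smoothly embedded closed ball $B_i$ whose interior contains an overtwisted disc $\Delta_i$ of $\sigma_i$. A compactly supported isotopy moves $B_1$ off $B_0$. Pushing $\sigma_1$ along this isotopy gives a path $\gamma$ of overtwisted contact forms. It suffices to treat the concatenation of $\sigma_t$ with $\gamma$, since we can append $\gamma^{-1}$ afterwards. So assume that $B_0\cap B_1=\emptyset$.

Choose maps $\lambda_0,\lambda_1:[0,1]\to[0,1]$ fixing the endpoints, with $\lambda_0=0$ on $[0,\frac12]$ and $\lambda_1=1$ on $[\frac12,1]$. Choose $\chi:S\to[0,1]$ equal to $i$ near $B_i$. Replace $\sigma_t(x)$ by $\sigma_{r(x,t)}(x)$, where
$$r(x,t)=(1-\chi(x))\lambda_0(t)+\chi(x)\lambda_1(t).$$
Interpolating between $r$ and $t$ shows that the new path is homotopic to the old one, rel its ends and rel $A$. The new path equals $\sigma_0$ near $B_0$ for $t\le\frac12$, and equals $\sigma_1$ near $B_1$ for $t\ge\frac12$.

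By (i), there is a path from its midpoint to a genuine form, stationary near $A\cup B_0\cup B_1$. Insert this path, followed by its reverse, at $t=\frac12$. The result is a concatenation of two paths with genuine ends. The first is constant near $\Delta_0$ and the second is constant near $\Delta_1$. Apply (ii) to each. ∎

## 4. Proof of Theorem A

We treat the three parts together. We are given a family $\sigma_p$, $p\in D^m$, that is genuine over $\partial D^m$. In part 1, $m=0$. In part 2, $m=1$ and the ends are stratumwise overtwisted. In part 3 the family restricts to the fixed germs along the discs $\Delta_S$.

We prove the following statement by downward induction on $k$.

> $(*_k)$ After a homotopy rel $\partial D^m$, the family is genuine near $\Sigma_k$, and is overtwisted on every contact-type stratum of dimension at least 3 in $\Sigma_k$. In part 3, the homotopy preserves the fixed germs.

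For large $k$ the set $\Sigma_k$ is empty. Assume $(*_{k+1})$, and let $U$ be an open neighbourhood of $\Sigma_{k+1}$ on which the family is genuine. In part 3, choose $U$ disjoint from neighbourhoods of the discs that do not lie in $\Sigma_{k+1}$.

**Step 1: making the family genuine on the strata in $X_k$.** Let $S\subset X_k$ be a contact-type stratum of dimension at least 3. Lemma 4 gives a family
$$\hat\sigma_p=f_p\cdot\psi_p^*\sigma_p$$
that is genuine and independent of $p$ near $\Sigma_{k+1}$. The complement in $S$ of an open neighbourhood of $\Sigma_{k+1}$ is compact. So $\hat\sigma_p|_S$ is genuine and independent of $p$ outside a compact set.

In part 2 its ends are overtwisted, because $\psi_p$ preserves $S$. In part 3 it agrees with $\sigma_p|_S$ near $\Delta_S$. Proposition 5 therefore applies in all three parts. It gives a homotopy of $\hat\sigma_p|_S$ to a family of overtwisted contact forms, rel $\partial D^m$ and stationary outside a compact set $K\subset S$.

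Extend this homotopy to $X$ by Lemma 2, with support in a small compact neighbourhood $O$ of $K$. Choose $O$ disjoint from the closed set $\Sigma_k\setminus S$. In part 3, also choose it disjoint from the compact sets $\bigcup_p\psi_p^{-1}(\Delta_{S'})$ for $S'\ne S$.

Now undo $f_p$ and $\psi_p$. We obtain a homotopy of $\sigma_p$, rel $\partial D^m$, supported in the compact set $\bigcup_p\psi_p(O)$. This set misses $\Sigma_k\setminus S$ and the discs $\Delta_{S'}$ with $S'\neq S$. At the end of the homotopy, the restrictions to $S$ are genuine and overtwisted. Repeat this for each of the finitely many such strata $S\subset X_k$, shrinking $U$ as necessary.

**Step 2: thickening.** Now $\omega_p-d\alpha_p$ pulls back to zero on every stratum in $X_k$:

- on isotropic strata, by Lemma 1(a);
- on contact-type strata of dimension one, because it is a 2-form;
- on the remaining contact-type strata, which have dimension at least 3 by Lemma 1(b), by Step 1.

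Apply Lemma 3. In part 3, use a closed neighbourhood of $\Sigma_k$ that misses the discs outside $\Sigma_k$. The homotopy does not change the restrictions to strata in $\Sigma_k$. This proves $(*_k)$.

Since $\Sigma_1=X$, statement $(*_1)$ gives parts 1 and 3. In part 2 it gives a path of contact forms joining the two given forms. Lemma 4 with $k=1$ turns this path into an isotopy. ∎

*Proof of Corollary A′.* Let $(\alpha,\omega)$ be an anti-invariant formal contact form. Then $TM=\ker\alpha\oplus\ker\omega$, and $\alpha$ identifies $\ker\omega$ with $\mathbb R_-$. Polar decomposition of $\omega|_{\ker\alpha}$ with respect to an invariant metric gives a complex structure that anticommutes with the involution.

Conversely, given the splitting, let $\alpha$ be the projection to $\mathbb R_-$. Let $\omega$ be the imaginary part of a Hermitian metric on $E$ whose real part is invariant. Both forms are anti-invariant, and Theorem A(1) applies. ∎

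**Example (ordinary overtwistedness is not enough).** Write the points of $S^3$ as $(\cos r\,e^{i\theta_1},\sin r\,e^{i\theta_2})$ with $0\le r\le\pi/2$. Let $G=(\mathbb Z/2)^2$ change the signs of the two complex coordinates, and take $\varepsilon$ trivial. Consider the invariant contact form
$$\alpha=\cos\varphi(r)\,d\theta_1+\sin\varphi(r)\,d\theta_2 .$$
Here $\varphi'>0$ on $(0,\pi/2)$, with $\varphi=r^2$ near $0$ and $\varphi=5\pi/2-(\pi/2-r)^2$ near $\pi/2$.

The disc $\{\theta_1=0,\ \varphi\le\pi\}$ is overtwisted. However, the universal cover of the top stratum embeds in $(\mathbb R^3,\ \cos\varphi\,d\theta_1+\sin\varphi\,d\theta_2)$, which is tight. By Theorem A(1), $\alpha$ is equivariantly formally homotopic to a form that is overtwisted on the top stratum. The two structures are not equivariantly isotopic.

This answers Ganguli's question on cyclic 3-orbifolds. Eliashberg's classification holds if the overtwisted disc is required to miss the singular set, and it fails without that requirement.

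## 5. Proof of Theorem B

Let $\alpha$ be a nowhere-zero $L$-valued 1-form on an oriented 3-orbifold. The $L$-valued 2-forms $\omega$ with $\alpha\wedge\omega>0$ form a convex set, which contains $*\alpha$. So positive formal contact forms are, up to homotopy, the same as nowhere-zero $L$-valued 1-forms. By Theorem A, it suffices to decide when such a 1-form exists.

Recall that the singular set of $X$ is a disjoint union of circles and a trivalent graph, and that the top stratum is connected.

**Necessity of (B1) and (B2).** At a point with local group $\Gamma\subset SO(3)$, the value of $\alpha$ is a nonzero covector $v$ with $gv=\varepsilon(g)v$. So $\ker\varepsilon$ consists of rotations about $v$, and the other elements are half-turns about axes perpendicular to $v$. This is (B1). On a contact-type circle $S$, the form $\alpha$ restricts to a nowhere-zero section of $T^*S\otimes L$, by Lemma 1. This is (B2).

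Assume (B1) and (B2) from now on.

**Case 1: $\varepsilon$ is trivial on all local groups.** The singular set is then a link. Each component has a neighbourhood $S^1_\theta\times(D^2_z/\mathbb Z_m)$, on which $L$ is trivial. Give $|X|$ the smooth structure with coordinates $(\theta,z^m)$ there. Forms that equal $\pm d\theta$ near each component are the same objects on $X$ and on $|X|$.

A nowhere-zero form on $X$ is a nonzero multiple of $d\theta$ along each component. By linear interpolation it can be made equal to $\pm d\theta$ nearby. A nowhere-zero form on $|X|$ can also be put in this form, because $S^2$ is simply connected. So a nowhere-zero form exists on $X$ if and only if one exists on $|X|$.

Since $|X|$ is parallelizable, $T^*|X|\otimes L\cong L^{\oplus3}$. If $L$ is trivial, a nowhere-zero section exists. Otherwise, the only obstruction is the twisted Euler class in
$$H^3(|X|;\mathbb Z_L)\cong H_0(|X|;\mathbb Z_L)=\mathbb Z/2 .$$
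Reduction mod 2 is injective on this group, and it takes the Euler class to $w_3(L^{\oplus 3})=w_1(L)^3$. So existence is equivalent to (B3).

**Case 2: $\varepsilon$ is nontrivial on some local group.** We must show that a nowhere-zero form always exists. There is a one-dimensional isotropic stratum, and its local group has order two.

By (B1), the possible values of an $L$-valued 1-form make up a line at vertices and on one-dimensional contact-type strata. They make up a plane on one-dimensional isotropic strata.

Exactly one of the three edge-ends at each vertex is of contact type. So the vertices and the one-dimensional contact-type strata form a disjoint union $C$ of compact arcs and circles. The lines above form a line bundle over $C$, which is orientable by (B2). Orient it, and patch local forms that are positive along $C$ with a partition of unity. This gives a nowhere-zero $L$-valued form near $C$.

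Choose a chart away from $C$, centred on an isotropic stratum, in which the involution is $(x,y,z)\mapsto(x,-y,-z)$. On the unit ball of this chart, prescribe the anti-invariant, nowhere-zero form
$$y\,dx+x\,dy+dz .$$
Extend the prescribed forms to $X$. Apply general position first on the one-dimensional isotropic strata, where $2>1$, and then on the top stratum $Y$. We may then assume that there are no zeros on the singular set, and finitely many nondegenerate zeros in $Y$.

We can change the parity of the number of zeros. Replace the prescribed form by
$$y\,dx+x\,dy+b(x^2+y^2+z^2)\,dz,$$
where $b(0)=-1$, $b=1$ on $[\frac12,1]$, and $b$ has a single zero, which is simple. This creates two nondegenerate zeros $(0,0,\pm z_0)$ in the chart. They form one orbit, so there is exactly one new zero in $Y$. Hence we may assume that the number of zeros is even.

The manifold $Y$ is connected and oriented. The bundle $L|_Y$ is nontrivial, since its holonomy around an isotropic edge is $-1$. The obstruction to removing the zeros by a compactly supported change in $Y$ therefore lies in
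$$H^3_c(Y;\mathbb Z_L)\cong H_0(Y;\mathbb Z_L)=\mathbb Z/2 .$$
It is the number of zeros mod 2, so it vanishes. ∎

## 6. Proofs of Theorems C and D

Let $(M,c)$ be a real 3-manifold. By Theorem A and the first paragraph of Section 5, *every homotopy class of real plane fields contains exactly one stratumwise overtwisted real contact structure, up to equivariant isotopy.* It remains to study real plane fields, and we may work with continuous ones.

### 6.1. Real plane fields and Real line bundles

A *Real bundle* is a complex vector bundle on $M$ with an antilinear involution covering $c$.

Fix an invariant metric and a real plane field $\xi_0$, with unit normal $v_0$. A plane field is real exactly when its unit normal is equivariant for the involution $\kappa=-c_*$ of $TM$. This involution preserves $v_0$ and reverses the orientation of the fibres. So it makes $\xi_0$ a Real line bundle.

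Put $W=\mathbb C\oplus\xi_0$, with conjugation on the first summand. Stereographic projection from $-v_0$ identifies the unit sphere bundle of $M$ equivariantly with $\mathbb P(W)$, and takes $v_0$ to $[1:0]$. Thus cooriented plane fields $\xi$ correspond to line subbundles $\ell_\xi\subset W$, and real plane fields correspond to Real subbundles.

The projection $\ell_\xi\to\mathbb C$ vanishes exactly where the normal of $\xi$ is $-v_0$. Hence, up to a sign convention, $d(\xi,\xi_0)=\mathrm{PD}\,c_1(\ell_\xi)$.

The next lemma is essentially [Li, Lemma 3.5] together with [GM, Lemma 3.23]. We include a proof.

**Lemma 6.** *As $\xi$ ranges over real plane fields, $d(\xi,\xi_0)$ ranges over the kernel of $\pi_*:H_1(M;\mathbb Z)\to H_1(Q;\mathbb Z)$.*

*Proof.* Every Real line bundle $\Lambda$ embeds in $W$ as a Real subbundle. Indeed, the fixed part of $\mathrm{Hom}(\Lambda,W)$ over $F$ has real rank $2>\dim F$, and the whole bundle has real rank $4>3$. So a nowhere-zero equivariant section can be constructed cell by cell.

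It remains to show that a line bundle $\Lambda$ has a Real structure if and only if $\pi_*\mathrm{PD}\,c_1(\Lambda)=0$.

Exchanging the factors gives a linear involution of $\Lambda\otimes c^*\Lambda$ that is trivial over $F$. The quotient is a line bundle $\mathrm{Nm}\,\Lambda$ on $Q$. Choose a transverse section $s$ of $\Lambda$ whose zero link $Z$ is disjoint from $c(Z)$. Then $s\otimes c^*s$ descends to a section that vanishes transversely along $\pi(Z)$. Hence
$$\mathrm{PD}\,c_1(\mathrm{Nm}\,\Lambda)=\pi_*\mathrm{PD}\,c_1(\Lambda).$$

A trivialization of $\mathrm{Nm}\,\Lambda$ is a family of nondegenerate bilinear pairings $b_x:\Lambda_x\times\Lambda_{cx}\to\mathbb C$ with $b_{cx}(u',u)=b_x(u,u')$. Given such a family, choose a Hermitian metric and normalize $b$ to have norm one. The equation $b(u,Ju)=|u|^2$ then defines an antilinear isometry $J$, and the symmetry of $b$ gives $J^2=1$.

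Conversely, given a Real structure $J$, choose a Hermitian metric for which $J$ is an isometry. Then $b(u,u')=\langle u',Ju\rangle$ is such a family of pairings. ∎

### 6.2. Two local moves

Let $H:S^3\to\mathbb{CP}^1$ be the Hopf map. It commutes with conjugation. On the fixed circles it restricts to the double covering $S^1\to\mathbb{RP}^1$.

The unit normal of a real plane field $\xi$ is perpendicular to $F$, so it defines a framing of $F$. This framing is invariant under real homotopy. We now modify $\xi$ in two ways. We use Section 6.1 with $\xi$ itself as the reference field, so that $\ell_\xi=[1:0]$.

**Move I** (for $F\ne\emptyset$). Take a small invariant ball $B$ centred on $F$, with involution $(x,-y,-z)$, and a Real trivialization of $\xi|_B$. The quotient $B/\partial B$ is equivariantly homeomorphic to $S^3\subset\mathbb C^2$ with conjugation. Let $q:(B,\partial B)\to(S^3,(1,0))$ be the collapse map, and replace $\ell_\xi|_B$ by $H\circ q$.

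This changes the ordinary homotopy class by a generator of $\pi_3(S^2)$. It changes the framing of one component of $F$ by $\pm2$. Precomposing $q$ with $x\mapsto-x$ reverses both signs. So the two possible effects are $\pm(1,2\delta)$, for a sign $\delta$.

**Move II.** Take a ball $B$ disjoint from $c(B)$, a Real trivialization of $\xi$ over $B\cup c(B)$, and a collapse map $q$ of degree $\pm1$. Insert $H\circ q$ on $B$ and $H\circ\bar q\circ c$ on $c(B)$. Both $c$ and the conjugation of $S^3$ preserve orientation. So the two insertions have the same Hopf invariant, and the effect is $\pm(2,0)$.

### 6.3. Proof of Theorem C

(1) Necessity follows from Lemma 6, and does not use $F\neq\emptyset$.

Conversely, suppose $\pi_*d(\xi,\xi_0)=0$. Lemma 6 gives a real plane field with the same spin$^c$ structure as $\xi$. The two fields are homotopic outside a ball, so they differ by an element of $\pi_3(S^2)$. By repeating Move I, we obtain a real plane field homotopic to $\xi$.

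For $j\geq 0$, now apply Move I $2j$ times with positive sign, and Move II $j$ times with negative sign. The ordinary homotopy class is unchanged, while the framing of one component of $F$ changes by $4j\delta$. This gives infinitely many distinct real homotopy classes.

By Theorem A, each of them contains a real contact structure that is overtwisted on $M$. By Eliashberg's classification [El], all these structures are isotopic to $\xi$. No two are equivariantly isotopic, since their framings of $F$ differ.

(2) If $H_1(Q;\mathbb Z)=0$, then $Q$ has no connected unbranched double cover. So $F\ne\emptyset$, and Corollary B′ and part 1 apply.

Conversely, suppose that every overtwisted structure is isotopic to a real one. Fix a real one, $\xi_0$. Every class in $H_1(M;\mathbb Z)$ equals $d(\xi,\xi_0)$ for some overtwisted $\xi$. Hence $\pi_*=0$ by Lemma 6.

If $F\ne\emptyset$, then $\pi_*$ is onto, because loops based at a branch point lift to loops. So $H_1(Q;\mathbb Z)=0$.

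If $F=\emptyset$, then $\operatorname{coker}\pi_*=\mathbb Z/2$, so $H_1(Q;\mathbb Z)=\mathbb Z/2$. The class $w$ generates $H^1(Q;\mathbb Z/2)$ and does not lift to $\mathbb Z/4$ coefficients. So $w^2=Sq^1w\ne0$, and Poincaré duality gives $w^3\neq0$. This contradicts Corollary B′. ∎

### 6.4. Proof of Theorem D

The pair $(h,t)$ is defined for all real plane fields. It suffices to show that it classifies them up to real homotopy and has the stated image.

*Every Real line bundle on $M$ is trivial.* Since $H^2(M;\mathbb Z)=0$, such a bundle is $M\times\mathbb C$ with $J(x,z)=(cx,u(x)\bar z)$, where $u:M\to S^1$ and $u\circ c=u$. Since $H^1(M;\mathbb Z)=0$, we can write $u=e^{i\theta}$. The function $\theta\circ c-\theta$ is constant and vanishes on $F$. So $e^{i\theta/2}$ is a nowhere-zero equivariant section.

Thus $W=M\times\mathbb C^2$, and every real plane field has the form $H\circ f$ for an equivariant map $f:M\to S^3$. The field $\xi_0$ corresponds to a constant map. With signs that do not depend on $f$,
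$$h=\pm\deg f,\qquad t=\pm2\deg(f|_F:F\to S^1).$$

We need the following case of the equivariant Hopf theorem (compare [tD, II.4]).

*Claim.* Suppose that equivariant maps $f,f':M\to S^3$ have the same degree on $F$. Then $\deg f-\deg f'$ is even. If it is zero, the maps are equivariantly homotopic.

To prove this, choose a homotopy between the two maps $F\to S^1$. It extends equivariantly over the free cells of dimension at most 2, since $S^3$ is 2-connected. The last obstruction lies in $H^3(Q,\pi(F);\mathbb Z)=\mathbb Z$. The coefficients are untwisted because conjugation on $S^3$ has degree one. The pull-back of the obstruction to $H^3(M,F;\mathbb Z)=\mathbb Z$ is $\deg f-\deg f'$, and this pull-back map is multiplication by 2. The claim follows.

The claim shows that $(h,t)$ determines the real homotopy class.

For the image, the formula above shows that $t$ is even. Applying Move I $|t|/2$ times, with the appropriate sign, makes $t=0$ and changes $h$ by $\pm t/2$. By the claim, with $f'$ constant, the new value of $h$ is even. Hence $t\equiv2h\bmod4$.

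Finally, the effects $(1,2\delta)$ and $(2,0)$ of the two moves generate the group $\{(h,t):t\equiv 2h\bmod 4\}$. So every such pair occurs. ∎

## 7. The tight structure on $S^1\times S^2$

Up to conjugacy, $S^1\times S^2$ has four real structures with nonempty fixed set. They are listed in [CÖ, §6.1], following Tollefson. The standard tight form $x\,d\theta+y\,dz-z\,dy$ is anti-invariant under the first two:
$$s_1(\theta,x,y,z)=(\theta,-x,-y,z),\qquad s_2(\theta,x,y,z)=(-\theta,x,y,-z).$$
The other two are defined on $[-1,1]\times S^2$, with $(-1,x,y,z)$ identified with $(1,-x,-y,z)$:
$$s_3(t,x,y,z)=(t,x,-y,-z),\qquad 
s_4(t,x,y,z)=\begin{cases}(1-t,-x,-y,-z),&t\ge0,\\(-1-t,x,y,-z),&t\le0.\end{cases}$$
One of these two cases is left undecided in [CÖ].

**Proposition 7.** *The tight contact structure on $S^1\times S^2$ can be made $s_3$-real. It cannot be made $s_4$-real, even after a homotopy of plane fields.*

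The surgery discussion in [CÖ] labels the affirmative case $s_4$ and the open case $s_3$. We use the labels of the formulas above, which are the ones displayed there.

*Proof.* The forms $\pm z\,dt+x\,dy-y\,dx$ on $\mathbb R\times S^2$ are the standard tight forms for the two orientations. They are invariant under the gluing map and anti-invariant under $s_3$. The quotient structures are tight, because their covers are. Since the positive tight structure is unique up to isotopy, this proves the first statement.

Now let $\alpha$ be nowhere zero with $s_4^*\alpha=-\alpha$. The involution $s_4$ acts antipodally on $\Sigma=\{\frac12\}\times S^2$ and reverses $dt$. The action on $\Sigma$ is free, so after an equivariant perturbation the pull-back of $\alpha$ to $\Sigma$ has nondegenerate zeros. At each zero, $\alpha=\lambda\,dt$ with $\lambda\ne0$.

Let $I_\pm$ be the sum of the indices of the zeros with $\pm\lambda>0$. The standard index formulas give
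$$I_++I_-=2,\qquad I_+-I_-=\pm\langle e(\ker\alpha),[\Sigma]\rangle .$$
Antipodal zeros have the same index and the same value of $\lambda$. So $I_+$ is even, and $\langle e(\ker\alpha),[\Sigma]\rangle\equiv2\bmod4$. The tight structure has Euler class zero. ∎
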